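\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\mathbf e}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title[Elliptic Macdonald constant terms and black hole entropy]
{Modular properties of the elliptic Macdonald constant term and the entropy of black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An elliptic deformation of Macdonald's constant term of type $gl_N$, the superconformal index of $\mathcal N=4$ Yang--Mills theory, is studied uniformly in $N$. For small periods, a three-term relation of $\SL(3,\Z)$ type is proved with an error exponentially small in $N$. It gives the large $N$ asymptotics of the index at fixed periods. It also gives a Hardy--Ramanujan formula for the coefficients, whose exponent is the Bekenstein--Hawking entropy of large supersymmetric black holes in $AdS_5$.
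\end{abstract}
\maketitle

\section{Introduction}

Elliptic hypergeometric integrals are expected to play for $\SL(3,\Z)$ the role that theta functions play for $\SL(2,\Z)$. Felder and Varchenko showed this for a one-dimensional integral attached to $sl_2$ \cite{FV2}. In \cite{FV3} they deduced the modular properties of hypergeometric theta functions and elliptic Macdonald polynomials. Their conjecture relating these functions to traces of intertwiners was proved by Sun \cite{Su}. The mechanism behind their modular identities is that the phase function obeys a three-term relation, after which only a Gaussian integral or a Poisson summation remains.

The classical use of modularity is to find the growth of Fourier coefficients. Here we make this mechanism work for an integral of arbitrary dimension $N$, uniformly in $N$, and put it to that use. The integral $I_N(\Delta,\tau,\sigma)$ is built from the phase function of \cite{FV3}. It depends on two periods $\tau,\sigma$ and on three parameters with $\Delta_1+\Delta_2+\Delta_3=\tau+\sigma-1$. It degenerates to the constant term of the weight of the Macdonald polynomials. It is also the superconformal index of $\mathcal N=4$ Yang--Mills theory with gauge group $U(N)$ \cite{KMMR}. The question raised in \cite{KMMR} is whether its coefficients account for the entropy, of order $N^2$, of the supersymmetric black holes in $AdS_5\times S^5$ \cite{GR,KLR}.

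We prove that, on an open set of parameters independent of $N$,
\begin{equation}\label{e-intro}
I_N\ \sim\ e^{-\pi i/12}\,N\,
\frac{\eta(\tau)\,\eta(\sigma)}{\prod_{r=1}^3\eta(\Delta_r/\tau)\,\eta(\Delta_r/\sigma)}\,
\exp\Big(-\pi iN^2\,\frac{\Delta_1\Delta_2\Delta_3}{\tau\sigma}\Big),
\qquad N\to\infty,
\end{equation}
with an exponentially small relative error (Theorem \ref{t-large}). Here $\eta$ is Dedekind's function. Formula \eqref{e-intro} comes from a three-term modular relation for $I_N$ (Theorem \ref{t-mod}). We then obtain an asymptotic formula for the coefficients of $I_N$, valid as soon as the charges exceed a fixed multiple of $N^2$. Its exponent is exactly the Bekenstein--Hawking entropy (Theorem \ref{t-bh}). The angular momenta and the electric charges need not be equal.

The answer was predicted by physicists. The exponent in \eqref{e-intro} was found from gravity in \cite{HHZ,CCMM} and from the index in \cite{CKKN,BM}. The derivations from the index are of two kinds.

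In the first kind, $N$ is fixed and $\tau,\sigma\to0$ \cite{CKKN,Ho,Ar}. The integral then reduces to a Gaussian integral of Macdonald--Mehta type, which produces the factor $N$ \cite{GHLP,AM,CK}. The errors in this reduction are not controlled as $N$ grows, so the regime of black holes, with charges proportional to $N^2$, is not reached.

In the second kind, $\tau,\sigma$ are fixed and one evaluates the contribution of particular solutions of Bethe equations \cite{BM,ABMM} or of particular complex saddle points \cite{CJKN}. For $\tau=\sigma$, the constant factor and the exponentially small terms of this contribution are studied in \cite{ABMM}. The sum of the other contributions is not estimated.

A role for $\SL(3,\Z)$ in this problem was proposed in \cite{Ga}, and numerical evidence is given in \cite{Mu,ACKKN}. To our knowledge, neither \eqref{e-intro} nor its leading exponential order had been proved. In the picture
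\[
\begin{array}{ccc}
I_N(\Delta,\tau,\sigma)&\stackrel{\tau,\sigma\to0}{\longrightarrow}&\text{Gaussian integral}\\
\downarrow N\to\infty&&\downarrow N\to\infty\\
\text{Black holes of finite size}&\stackrel{\tau,\sigma\to0}{\longrightarrow}&\text{Cardy formula}
\end{array}
\]
we establish the left arrow. The main difficulty is that the integrand oscillates, so that even the error terms cannot be bounded by taking absolute values. We write these terms as sums of determinants. The poles met in moving the contours change the matrices by a perturbation of small rank, and this preserves the cancellation.

Our results require $|\tau|,|\sigma|$ to be smaller than a constant, which we do not compute. Correspondingly, they concern the black holes above a certain size. Small black holes are not treated.

\section{The elliptic hypergeometric integral}

\subsection{Definition}
Write $\e(x)=e^{2\pi ix}$ and $(a;x)=\prod_{j\ge0}(1-ax^j)$. Let $\|x\|$ be the distance from $x\in\R$ to $\Z$. For $\im\tau,\im\sigma>0$ put $p=\e(\tau)$, $q=\e(\sigma)$, and
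\[
\theta_0(z,\tau)=(\e(z);p)(p\,\e(-z);p),\qquad
\Gamma(z)=\Gamma(z,\tau,\sigma)=\prod_{j,k\ge0}\frac{1-p^{j+1}q^{k+1}\e(-z)}{1-p^jq^k\e(z)}.
\]
We have $\Gamma(z+\tau)=\theta_0(z,\sigma)\Gamma(z)$ and, for $0<\im z<\im(\tau+\sigma)$,
\begin{equation}\label{e-log}
\log\Gamma(z)=\sum_{m\ge1}\frac{\e(mz)-\e(m(\tau+\sigma-z))}{m(1-p^m)(1-q^m)}.
\end{equation}

Let $s_r=\e(\Delta_r)$, $r=1,2,3$, satisfy $|s_r|<1$ and $s_1s_2s_3=pq$. With the Haar probability measure on $U(N)$, define
\begin{equation}\label{e-I}
I_N=\int_{U(N)}\exp\Big(\sum_{m\ge1}\frac{f_m}m\,|\mathrm{Tr}\,U^m|^2\Big)dU,
\qquad f_m=1-\frac{\prod_r(1-s_r^m)}{(1-p^m)(1-q^m)}.
\end{equation}
By Weyl's integration formula and \eqref{e-log},
\[
I_N=\frac1{N!}\int_{(\R/\Z)^N}\F_N(u)\,du,\qquad
\F_N(u)=Z^N\prod_{i<j}F(u_i-u_j),
\]
where
\[
Z=(p;p)(q;q)\prod_r\Gamma(\Delta_r),\qquad
F(u)=\frac{\prod_r\Gamma(\Delta_r+u)\Gamma(\Delta_r-u)}{\Gamma(u)\Gamma(-u)}.
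\]
Here $1/(\Gamma(u)\Gamma(-u))=\theta_0(u,\tau)\theta_0(-u,\sigma)$. Each factor $\Gamma(\Delta_r+u)\Gamma(\Delta_r-u)$ is a translate of a phase function $\Omega_a(t)=\Gamma(t+a)/\Gamma(t-a)$ of \cite{FV3}. As $p,s_2,s_3\to0$, the product of the $F(u_i-u_j)$ becomes Macdonald's weight with parameters $q$ and $t=s_1$.

\subsection{The range of parameters}
For $M>1$ and $h>0$, let $\PP(M,h)$ be the set of points $P=(\Delta_1,\Delta_2,\Delta_3,\tau,\sigma)$ such that
\begin{equation}\label{e-bal}
\Delta_1+\Delta_2+\Delta_3=\tau+\sigma-1,
\end{equation}
\[
|\tau|,|\sigma|\le Mh,\quad
\im\tau,\ \im\sigma,\ \im\Delta_r\ge\frac hM,\quad
\im(\tau\sigma)\ge\frac{h^2}M,\quad \re\Delta_r\le-\frac1M .
\]
Set
\[
\omega=\frac\sigma\tau,\qquad \Phi=-\pi i\,\frac{\Delta_1\Delta_2\Delta_3}{\tau\sigma}.
\]
Square roots are principal. The letters $c,C$ denote positive constants, which may change from line to line. \emph{These constants, and those implied by $O$ and $\asymp$, depend only on $M$. We always assume $h\le h_0(M)$. Nothing of this depends on $N$.}

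The first lemma is a version of estimates used at fixed $N$, cf.\ \cite{Ra,Ho,Ar}.

\begin{lemma}\label{l-F}
Let $P\in\PP(M,h)$. Then $|Z|\le|e^\Phi|e^{C/h}$. There is a list of at most $C$ points $\zeta\in\C/\Z$ such that, for $|\im u|\le5Mh$,
\[
|F(u)|\le|e^{2\Phi}|\exp\Big(-\frac{c\|\re u\|^2}{h^2}+\frac Ch\Big)\prod_\zeta\max\Big(1,\frac h{|u-\zeta|}\Big).
\]
For real $u$ the last product may be omitted.
\end{lemma}

\begin{proof}
Let $b(x)=\frac3{2\pi^3}\sum_{m\ge1}m^{-3}\sin2\pi mx$. This is the odd periodic function equal to $x^3-\frac32x^2+\frac12x$ on $[0,1]$. Suppose that
\[
\frac h{2M}\le\im z\le\im(\tau+\sigma)-\frac h{2M}.
\]
The $m$-th term of \eqref{e-log} is then $O(m^{-3}h^{-2})$. For $mh\le1$ it equals $-i\sin(2\pi m\re z)/(2\pi^2m^3\tau\sigma)+O(m^{-2}h^{-1})$. Hence
\[
\log\Gamma(z)=-\frac{\pi i}{3\tau\sigma}\,b(\re z)+O(1/h).
\]
This covers $z=\Delta_r\pm u$ for real $u$.

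For complex $u$ we reach this strip by at most $C$ shifts by $\pm\tau$. Each shift contributes a factor $\theta_0(z',\sigma)^{\pm1}$ with $\im z'=O(h)$. Apart from at most $C$ of them, the factors $1-\e(w)$ of this theta function have $\im w\ge h$, and their product has modulus $e^{O(1/h)}$. The remaining ones lie in modulus between $c\min(h,\mathrm{dist}(w,\Z))$ and $C$. They give the points $\zeta$. In the same way $\theta_0(u,\tau)$, $\theta_0(-u,\sigma)$, $(p;p)$ and $(q;q)$ are at most $e^{C/h}$ in modulus.

Write $\Delta_r=-\alpha_r+O(h)$ with $\alpha_r\ge c$ and $\sum\alpha_r=1$. The main term in the resulting bound for $\log|F(u)|$ is
\[
\frac\pi3\re\Big(\frac i{\tau\sigma}\Big)V(\re u),\qquad V(x)=\sum_r\big(b(\alpha_r+x)+b(\alpha_r-x)\big).
\]
We have $\re(i/\tau\sigma)\asymp h^{-2}$ and $V(0)=6\alpha_1\alpha_2\alpha_3$. So at $u=0$ this term is $2\re\Phi+O(1/h)$. This also gives the bound for $Z$.

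For almost all $x\in(0,1/2)$,
\[
V''(x)/6=-1+\#\{r:\alpha_r<x\}-\#\{r:1-\alpha_r<x\}.
\]
Let $\alpha=\min\alpha_r$. The right hand side is $-1$ for $x<\alpha$. It is non-negative for $x>\alpha$: the inequality $1-\alpha_r<x$ holds for at most one $r$, and it forces the other two $\alpha$'s to be less than $x$. Since $V'(0)=V'(1/2)=0$, we get $V(x)\le V(0)-3\min(\|x\|,\alpha)^2$.
\end{proof}

\section{Theta functions of level $n$}

Let $X=(X_1,\dots,X_n)$ and $\rho=(\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2)$. Let $\A$ be the set of strictly decreasing $A\in\rho+\Z^n$ with $\sum A_i=0$. Let $\A_d$ be the subset where $\sum|A_i-\rho_i|\le2d$. Put
\[
D_A(X)=\det(X_i^{A_j}),\qquad \ell(A)=\frac1{2n}\sum_i(A_i^2-\rho_i^2).
\]
For $A\in\A_d$ we have
\begin{equation}\label{e-ell}
|A_i-\rho_i|\le d,\qquad 0\le\ell(A)\le d+d^2/n .
\end{equation}
If the $A_i$ are distinct modulo $n$, then $A=w(\rho+n\gamma)$ for a unique permutation $w$ and a unique $\gamma\in\Z^n$, and $\sum\gamma_i=0$. In this case set $\sgn A=\sgn w$. Otherwise set $\sgn A=0$.

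Up to a factor, there is only one antisymmetric theta function of level $n$ for $sl_n$. Macdonald's identity \cite{Ma} expresses it as a product:
\begin{equation}\label{e-mac}
\sum_{A\in\A}\sgn A\ x^{\ell(A)}D_A(X)=D_\rho(X)\,(x;x)^{n-1}\prod_{i\ne j}(xX_i/X_j;x).
\end{equation}
For a symmetric Laurent polynomial $E$, homogeneous of degree zero, write $D_\rho E=\sum_Ac_AD_A$ and define the polynomial
\[
L_x(E)=\sum_Ac_A\sgn A\ x^{\ell(A)} .
\]

Let $T_m=\sum X_i^m$. For a partition $\mu$ with $k_m$ parts equal to $m$, let $T_\mu=\prod T_{\mu_i}$ and $z_\mu=\prod m^{k_m}k_m!$. We write $|T_\mu|^2$ for the Laurent polynomial $T_\mu(X)T_\mu(X^{-1})$. By \eqref{e-mac} and the orthogonality of characters,
\begin{equation}\label{e-L}
L_x(E)=\frac1{(x;x)}\int_{U(n)}E\,\exp\Big(-\sum_{m\ge1}\frac{x^m\,|T_m|^2}{m(1-x^m)}\Big)dU .
\end{equation}

\begin{lemma}\label{l-theta}
Let $\mu$ be a partition of $d$.
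\begin{enumerate}
\item[(i)] For $A,B\in\A$ we have $\det\big(\e(A_iB_j/n)\big)=\sgn A\,\sgn B\ i^{n(n-1)/2}n^{n/2}$.
\item[(ii)] We have $D_\rho|T_\mu|^2/z_\mu=\sum_{A\in\A_d}c_AD_A$ with $\sum|c_A|\le4^d$.
\item[(iii)] If $3d\le n$, then $L_x(|T_\mu|^2)=z_\mu\prod_i(1-x^{\mu_i})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Adding $n$ to $A_i$ multiplies a row by $(-1)^{n-1}$, and similarly for columns. So we may assume $A=B=\rho$. The determinant is then $\prod_{j<k}2i\sin(\pi(k-j)/n)$.

(ii) The Frobenius character formula gives $\int_{U(n)}|T_\nu|^2dU\le z_\nu$, with equality for $|\nu|\le n$, cf.\ \cite{DS}. Hence $\sum|c_A|^2\le z_{\mu\cup\mu}/z_\mu^2\le4^d$. Only constituents of $(\C^n)^{\otimes d}\otimes(\C^{n*})^{\otimes d}$ occur, so $A\in\A_d$. An element of $\A_d$ is determined by two partitions of size at most $d$, so $\#\A_d\le4^d$. Now apply the Cauchy--Schwarz inequality.

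(iii) Modulo $x^{n-d+1}$, formula \eqref{e-L} involves only the moments $\int|T_\nu|^2$ with $|\nu|\le n$. Therefore, to this order, $L_x(|T_\mu|^2)$ equals
\[
\frac1{(x;x)}\prod_m\sum_{l\ge0}\frac{m^{k_m}(k_m+l)!}{l!}\Big(\frac{-x^m}{1-x^m}\Big)^l
=z_\mu\prod_m(1-x^m)^{k_m}.
\]
By \eqref{e-ell}, both sides of (iii) are polynomials of degree at most $2d\le n-d$.
\end{proof}

\section{Modular transformation properties}

\subsection{Formulas}
Call $P\in\PP(M,h)$ \emph{regular} if $\omega\notin\R$ and
\[
|m\omega-l|\ge\frac1{M(|m|+|l|)}\qquad\text{for all }(m,l)\in\Z^2\setminus\{0\}.
\]
For regular $P$ define
\[
\varphi^\tau_m=\frac1{1-\e(m\sigma/\tau)}\Big(1-\frac{\prod_r(1-\e(m\Delta_r/\tau))}{1-\e(-m/\tau)}\Big),
\qquad
E^\tau_d=\sum_{|\mu|=d}\frac{|T_\mu|^2}{z_\mu}\prod_i\varphi^\tau_{\mu_i}.
\]
Define $\varphi_m^\sigma$ and $E_d^\sigma$ by exchanging $\tau$ and $\sigma$. Note that
\[
E^\tau:=\sum_dE^\tau_d=\exp\sum_m\varphi_m^\tau|T_m|^2/m .
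\]

\begin{thm}\label{t-mod}
There is $\kappa=\kappa(M)>0$ such that for all $N\ge1$ and all regular $P\in\PP(M,h)$,
\[
I_N=\frac N{\sqrt{\tau\sigma}}\ \e\Big(\frac18-\frac{\omega+\omega^{-1}}{24}\Big)\,e^{N^2\Phi}
\Big(B_N^\tau B_N^\sigma+O(e^{-cN/h^2})\Big),
\]
where, in $N$ variables,
\[
B_N^\tau=\sum_{d\le\kappa N/h}L_{\e(\sigma/\tau)}(E_d^\tau),\qquad
B_N^\sigma=\sum_{d\le\kappa N/h}L_{\e(\tau/\sigma)}(E_d^\sigma).
\]
\end{thm}

To see that this is a three-term relation, let $\im\omega>0$. By \eqref{e-I} and \eqref{e-L}, the untruncated series $B_N^\tau$ has the sum
\[
I_N(\Delta/\tau,-1/\tau,\sigma/\tau)\big/(\e(\omega);\e(\omega)).
\]
The series $B_N^\sigma$ is the same expansion at $(\Delta/\sigma,-1/\sigma,\tau/\sigma)$, where the last period lies in the lower half plane.

The next theorem holds at all points, including those with $\tau=\sigma$. Let $\eta(x)=\e(x/24)(\e(x);\e(x))$ and
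\[
H(P)=e^{-\pi i/12}\,\frac{\eta(\tau)\,\eta(\sigma)}{\prod_r\eta(\Delta_r/\tau)\,\eta(\Delta_r/\sigma)} .
\]

\begin{thm}\label{t-large}
For all $N\ge1$ and all $P\in\PP(M,h)$,
\[
I_N=N\,H(P)\,e^{N^2\Phi}\,\big(1+O(e^{-cN/h})\big).
\]
\end{thm}

The proofs occupy the rest of this section. On $\PP(M,h)$, the imaginary parts of $-1/\tau$, $-1/\sigma$, $\Delta_r/\tau$, $\Delta_r/\sigma$ are at least $c/h$. Fix $\varepsilon=e^{-c_0/h}$, with $c_0=c_0(M)>0$, so that the values of $\e$ at these points are at most $\varepsilon^2$ in modulus. At a regular point $|1-\e(m\omega^{\pm1})|\ge c/m$. Hence
\begin{equation}\label{e-phi}
|\varphi^\tau_m|\le\varepsilon^m,\qquad |(1-\e(m\omega))\varphi^\tau_m|\le\varepsilon^m .
\end{equation}
There are at most $2^d$ partitions of $d$. So Lemma \ref{l-theta}(ii) gives, in any number of variables,
\begin{equation}\label{e-c}
D_\rho E_d^\tau=\sum_{A\in\A_d}c^\tau_{d,A}D_A,\qquad\sum_A|c^\tau_{d,A}|\le(8\varepsilon)^d .
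\end{equation}
The same holds with $\tau$ and $\sigma$ exchanged. Finally, fix $\delta=\delta(M)\in(0,1/16]$ so small that
\begin{equation}\label{e-delta}
|\e(x/\tau)|,\ |\e(x/\sigma)|\le\varepsilon^{-1/16}\qquad\text{for }|x|\le2\delta .
\end{equation}
Any smaller constant $\delta$ would serve as well.

\subsection{Transformation of the integrand}
Put
\[
\Lambda=\e\Big(\frac18-\frac{\omega+\omega^{-1}}{24}\Big)e^\Phi .
\]

\begin{lemma}\label{l-mod}
Let $P$ be regular and $u\in[-\delta,\delta]^n$. Put $X_i^a=\e(au_i/\tau)$ and $Y_i^a=\e(au_i/\sigma)$. Then
\[
\F_n(u)=\frac{(-1)^{n(n-1)/2}\Lambda^{n^2}}{(\sqrt{\tau\sigma})^{n}}
\exp\Big(-\frac{\pi i}{\tau\sigma}\sum_{i<j}(u_i-u_j)^2\Big)
(D_\rho E^\tau)(X)\,(D_\rho E^\sigma)(Y).
\]
\end{lemma}

\begin{proof}
By symmetry assume $\im\omega>0$. The three-term relation \cite[Theorem 4.1]{FV1} says that
\[
\Gamma(z,\tau,\sigma)=e^{-\pi i\mathcal Q(z)}\,\frac{\Gamma(z/\tau,-1/\tau,\omega)}{\Gamma((z-\tau)/\sigma,-1/\sigma,-1/\omega)},
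\]
where, with $z_0=(\tau+\sigma-1)/2$,
\[
\mathcal Q(z)=\frac{(z-z_0)^3}{3\tau\sigma}-\frac{(\tau^2+\sigma^2+1)(z-z_0)}{12\tau\sigma}.
\]
Let $\mathcal Q_1(u)=\sum_r\mathcal Q(\Delta_r+u)-\mathcal Q(u)$. The four numbers $z_0,\Delta_r-z_0$ have sum zero, and their cubes have sum $3\Delta_1\Delta_2\Delta_3$. Hence
\[
-\pi i\big(\mathcal Q_1(u)+\mathcal Q_1(-u)\big)=2\Phi .
\]

Write $x=\e(\omega)$, $x'=\e(-1/\omega)$, $X=\e(u/\tau)$, $Y=\e(u/\sigma)$, with $|u|\le2\delta$. Insert the product formulas and separate the factors that involve only $x,x',X,Y$. We get
\[
\frac{\prod_r\Gamma(\Delta_r+u)}{\Gamma(u)}=e^{-\pi i\mathcal Q_1(u)}\,\frac{(X;x)}{(x'Y;x')}\,e^{R(u)} .
\]
Expanding the logarithms of the other factors gives
\[
R(u)+R(-u)=\sum_{m\ge1}\frac{\varphi_m^\tau(X^m+X^{-m})+\varphi_m^\sigma(Y^m+Y^{-m})}m .
\]
The transformation laws of $\eta$ and of Jacobi's theta function under $\omega\mapsto-1/\omega$ read
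\[
\frac{(x;x)}{\tau\,(x';x')}=\frac{\Lambda e^{-\Phi}}{\sqrt{\tau\sigma}},\qquad
\frac{(X;x)(X^{-1};x)}{(x'Y;x')(x'Y^{-1};x')}=4\Lambda^2e^{-2\Phi}\,e^{-\frac{\pi iu^2}{\tau\sigma}}\sin\frac{\pi u}\tau\,\sin\frac{\pi u}\sigma .
\]
Since $Z$ is the limit of $\prod_r\Gamma(\Delta_r+u)/((1-\e(u))\Gamma(u))$ as $u\to0$, it follows that
\[
Z=\frac{\Lambda\,e^{R(0)}}{\sqrt{\tau\sigma}},\qquad
F(u)=4\Lambda^2e^{-\frac{\pi iu^2}{\tau\sigma}}\sin\frac{\pi u}\tau\,\sin\frac{\pi u}\sigma\ e^{R(u)+R(-u)} .
\]
Multiply these formulas, and use $D_\rho(X)=\prod_{j<k}2i\sin(\pi(u_j-u_k)/\tau)$.
\end{proof}

\subsection{Reduction to determinants}
The integrand $\F_N$ is invariant under simultaneous translation of the $u_i$. We use this to place most of the variables near zero.

Let $\psi$ be the odd $1$-periodic function equal to $x$ on $[0,\frac14]$ and to $\frac12-x$ on $[\frac14,\frac12]$. Put
\[
g=\int_\R e^{-\pi iy^2/\tau\sigma}dy=\e(-1/8)\sqrt{\tau\sigma}.
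\]
Define
\[
\chi(u)=\frac1g\sum_i\psi'(u_i)\cdot\exp\Big(-\frac{\pi i}{\tau\sigma}\Big(\sum_i\psi(u_i)\Big)^2\Big)
\]
if at most $\delta N/2$ of the $u_i$ have $\|u_i\|>\delta$, and $\chi(u)=0$ otherwise. Let $I_{N,k}$ be the part of $\frac1{N!}\int\F_N\chi\,du$ in which exactly $k$ variables have $\|u_i\|>\delta$. It is holomorphic in $P$.

\begin{lemma}\label{l-cluster}
For $P\in\PP(M,h)$,
\[
I_N=\sum_{0\le k\le\delta N/2}I_{N,k}+O\big(|e^{N^2\Phi}|\,e^{-cN^2/h^2}\big).
\]
\end{lemma}

\begin{proof}
Let $W(u)=\int_0^1\chi(u_1-t,\dots,u_N-t)\,dt$. Then $\int\F_N\chi=\int\F_NW$ and $|W|\le CN/h$.

Suppose first that all but at most $\delta N/2$ of the $u_i$ lie within $\delta/8$ of some point, say $0$. The counting condition in $\chi(u-t)$ then holds for $|t|\le\delta/2$ and fails for $\|t\|>2\delta$. On $|t|\le2\delta$ the function $y(t)=\sum\psi(u_i-t)$ has $-y'\ge15N/16$. Also $|y(0)|\le\delta N/4$. So $gW(u)$ is the integral of $e^{-\pi iy^2/\tau\sigma}$ over a set containing $[-\delta N/5,\delta N/5]$. Hence $W(u)=1+O(e^{-cN^2/h^2})$, while $|\F_N|\le|e^{N^2\Phi}|e^{CN^2/h}$ by Lemma \ref{l-F}.

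For any other $u$, at least $\delta N^2/4$ pairs have $\|u_i-u_j\|>\delta/8$. Then Lemma \ref{l-F} gives $|\F_N(u)|\le|e^{N^2\Phi}|e^{-cN^2/h^2}$.
\end{proof}

Fix $k\le\delta N/2$ and put $n=N-k$. Call the $k$ distant variables $v_1,\dots,v_k$, and let $s=\frac1n\sum\psi(v_l)$. Then $|s|\le\delta/4$. For the other variables put $x_i=u_i+s$, so that $x_i$ runs over $\mathcal J=[s-\delta,s+\delta]$. The function $\chi$ was chosen because of the identity
\[
\sum_{i<j}(u_i-u_j)^2+\Big(\sum_iu_i+ns\Big)^2=n\sum_ix_i^2 .
\]
Let $P$ be regular. Apply Lemma \ref{l-mod} and \eqref{e-c}; the series converge uniformly by \eqref{e-delta}. Since $\sum A_i=0$, the $D_A$ are unchanged by the shift by $s$. Integrating each product of two determinants by Andr\'eief's formula, we obtain
\begin{equation}\label{e-Ik}
I_{N,k}=\frac{(-1)^{n(n-1)/2}\Lambda^{n^2}}{g\,k!\,(\sqrt{\tau\sigma})^{n}}
\int_{\|v_l\|>\delta}\Big(n+\sum_l\psi'(v_l)\Big)\F_k(v)\,K(v)\,dv,
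\end{equation}
\begin{equation}\label{e-K}
K(v)=\sum_{d,d'\ge0}\ \sum_{A\in\A_d,\,B\in\A_{d'}}c^\tau_{d,A}\,c^\sigma_{d',B}\,\det(m_{ab})_{a\in A,\,b\in B}.
\end{equation}
Here
\begin{gather*}
m_{ab}=\int_{\mathcal J}w(x)\,G(x)\,\e\Big(\frac{ax}\tau+\frac{bx}\sigma\Big)dx,\\
w(x)=e^{-\pi inx^2/\tau\sigma},\qquad G(x)=\prod_{l=1}^kF(x-s-v_l).
\end{gather*}
Completing the square gives
\begin{equation}\label{e-square}
w(x)\,\e\Big(\frac{ax}\tau+\frac{bx}\sigma\Big)=\e\Big(\frac{a^2\omega+b^2\omega^{-1}+2ab}{2n}\Big)\,w\Big(x-\frac{a\sigma+b\tau}n\Big).
\end{equation}
For $a,b\in\rho$, the centres $(a\sigma+b\tau)/n$ fill the parallelogram that appears in \cite{CJKN}.

Let $\kappa$ be small enough. Then $|w(x-\xi)|\le e^{-cnx^2/h^2}$ for real $|x|\ge\delta$ and complex $|\xi|\le4M\kappa$. So for $k=0$ and $|a|,|b|\le2\kappa n/h$,
\begin{equation}\label{e-gauss}
m_{ab}=\frac g{\sqrt n}\ \e\Big(\frac{a^2\omega+b^2\omega^{-1}}{2n}\Big)\Big(\e\Big(\frac{ab}n\Big)+O(e^{-cn/h^2})\Big).
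\end{equation}

\subsection{An estimate for the determinants}
The next lemma is the main step. The point is that its bound loses no factor $e^{Cn^2}$, and not even a factor $n^{Cn}$.

\begin{lemma}\label{l-det}
Let $P$ be regular and $y=\min(1,|\im\omega|)$. For $A\in\A_d$ and $B\in\A_{d'}$,
\[
|\det(m_{ab})|\le C^n\,\Big|e^{2kn\Phi}\,\e\Big(\frac{n^2(\omega+\omega^{-1})}{24}\Big)\Big|\,
\big(y^{-C}e^{-c/h^2}\big)^{kn}\,\varepsilon^{-(d+d')/2}.
\]
\end{lemma}

\begin{proof}
By symmetry assume $\im\omega>0$. Call an index \emph{small} if its absolute value is at most $n$, and \emph{large} otherwise. For small indices put
\[
\nu_a=|\e(a^2\omega/2n)|,\qquad\nu'_b=|\e(b^2\omega^{-1}/2n)| .
\]
For large indices put $\nu_a=\varepsilon^{-|a|/16}$ and $\nu'_b=\varepsilon^{-|b|/16}$. We replace $G$ by $e^{-2k\Phi}G$, which accounts for the factor $e^{2kn\Phi}$.

If $|\re x|\le\delta/2$, then $\|\re x-s-v_l\|\ge\delta/4$ for all $l$. So Lemma \ref{l-F} gives a list of at most $Ck$ points $\zeta\in\C$ such that
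\begin{equation}\label{e-G}
|G(x)|\le e^{-ck/h^2}\prod_\zeta\max\Big(1,\frac h{|x-\zeta|}\Big)\qquad\text{for }|\re x|\le\frac\delta2,\ \ |\im x|\le5Mh .
\end{equation}
For real $x$ the product may be omitted. In particular, $G$ has at most $Ck$ poles in this rectangle, counted with multiplicity. On the whole real line $|G|\le e^{Ck/h}$.

\emph{A bound for all entries.}
For real $x$ we have $|w(x)|\le e^{-cnx^2/h^2}$. Since $k\le n$, it follows that $|wG|\le e^{-ck/h^2}|w|^{1/2}$ on $\mathcal J$. For small $a$ we have $|\e(ax/\tau)||w(x)|^{1/4}\le e^{Cn}\nu_a$. For large $a$ we have $|\e(ax/\tau)|\le\nu_a$ by \eqref{e-delta}. The same holds for $b$. Therefore
\begin{equation}\label{e-all}
|m_{ab}|\le e^{Cn}\,e^{-ck/h^2}\,\nu_a\nu'_b\qquad\text{for all }a,b.
\end{equation}

\emph{A better bound, up to a matrix of small rank.}
We claim that for small $a,b$ one can write $m_{ab}=m'_{ab}+m''_{ab}$, where the matrix $m''$ has rank at most $Ck$ and
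\begin{equation}\label{e-good}
|m'_{ab}|\le\frac{C\,\Pi_a}{\sqrt n}\,e^{-ck/h^2}\,\nu_a\nu'_b,\qquad\Pi_a\ge1,\qquad\prod_a\Pi_a\le(2/y)^{Ckn}.
\end{equation}
For $k=0$ this follows from \eqref{e-gauss}, with $m''=0$ and $\Pi_a=1$.

Let $k\ge1$. For $t\in[0,1]$ put $x_a=(a+t)\sigma/n$ and $\delta_t=(1+t)\delta/4$. Let $\mathcal C_a$ be the polygonal path with successive vertices
\[
-\delta_t,\quad-\delta_t+i\im(x_a-2\tau),\quad x_a-2\tau,\quad x_a+2\tau,\quad\delta_t+i\im(x_a+2\tau),\quad\delta_t .
\]
It lies in the rectangle of \eqref{e-G}. Put
\[
\Pi_a=y^{-1/2}\prod_\zeta\max\big(1,h/\mathrm{dist}(\zeta,\mathcal C_a)\big).
\]

We choose $t$ by averaging. Consider the signed distance from $\zeta$ to the line containing a given side of $\mathcal C_a$. For the three middle sides it is an affine function of $(a+t)/n$, with slope at least $cyh$ in absolute value. For the two vertical sides it is an affine function of $t$ with slope $\pm\delta/4$. Since the logarithm is locally integrable,
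\[
\int_0^1\sum_{|a|\le n}\log\max\big(1,h/\mathrm{dist}(\zeta,\mathcal C_a)\big)\,dt\le Cn\log(2/y).
\]
Summing over $\zeta$, we find $t$ for which the last inequality of \eqref{e-good} holds. For this $t$ the paths avoid the poles of $G$.

Define $m'_{ab}$ by replacing the part $[-\delta_t,\delta_t]$ of $\mathcal J$ with $\mathcal C_a$. The path does not depend on $b$. By the residue theorem, each row of $m''=m-m'$ is a linear combination of the vectors $\big(b^j\e(b\zeta/\sigma)\big)_b$, where $\zeta$ is a pole of $G$ in the rectangle and $j$ is less than its order. So $m''$ has rank at most $Ck$.

To estimate $m'_{ab}$, use \eqref{e-square} with $a+t$ in place of $a$, and put $x_{ab}=x_a+b\tau/n$. The extra factor $\e(-tx/\tau)$ is at most $e^{C/h}$ in modulus. So the integrand is bounded by
\[
e^{C/h}\,\nu_a\nu_b'\,|w(x-x_{ab})\,G(x)| .
\]
On the three middle sides we have $x-x_{ab}=\pm(\beta\tau+\xi)$ with $\beta,\xi\ge0$, and
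\[
\log|w(\beta\tau+\xi)|=\pi n\Big(\beta^2\im\frac1\omega+2\beta\xi\im\frac1\sigma+\xi^2\im\frac1{\tau\sigma}\Big)
\le-cn\Big(y\beta^2+\frac{\xi^2}{h^2}\Big).
\]
Hence the integral of $|w(x-x_{ab})|$ over these sides is at most $C/\sqrt{ny}$. On the vertical sides and on $\mathcal J\setminus[-\delta_t,\delta_t]$, the difference $x-x_{ab}$ is within $O(h)$ of a real number of modulus at least $\delta/4$. There $|w(x-x_{ab})|\le e^{-cn/h^2}$. Now use \eqref{e-G} on $\mathcal C_a$, and $|G|\le e^{Ck/h}$ on the real part. As $1\le k\le n$, the factors $e^{C/h}$ and $e^{Ck/h}$ are absorbed. This proves \eqref{e-good}.

\emph{The determinant.}
Divide $m_{ab}$ by $\Pi_ae^{-ck/h^2}\nu_a\nu'_b$, where $\Pi_a=1$ for large $a$. By \eqref{e-all}, the resulting $n\times n$ matrix $\hat m$ has operator norm at most $e^{Cn}$.

A large $A_i$ has $|A_i-\rho_i|\ge|A_i|/2\ge n/2$. So there are at most $4(d+d')/n$ large rows and columns. By \eqref{e-good}, $\hat m$ is therefore the sum of a matrix $\hat m'$ with $\sum|\hat m'_{ab}|^2\le Cn$ and a matrix of rank
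\[
\varrho\le Ck+4(d+d')/n .
\]
The singular values, in decreasing order, satisfy $\mathsf s_{j+\varrho}(\hat m)\le\mathsf s_j(\hat m')$. The inequality between the arithmetic and geometric means gives
\[
|\det\hat m|\le e^{Cn\varrho}\Big(\frac{Cn}{n-\varrho}\Big)^{(n-\varrho)/2}\le C^n\,e^{C(kn+d+d')} .
\]
The second factor in the middle expression is omitted if $\varrho=n$.

It remains to restore the weights. For both small and large $A_i$,
\[
\nu_{A_i}\le\nu_{\rho_i}\,(C\varepsilon^{-1/8})^{|A_i-\rho_i|},
\]
and similarly for $B$. Moreover $\sum\rho_i^2=n(n^2-1)/12$, so
\[
\prod_i\nu_{\rho_i}\nu'_{\rho_i}=\big|\e\big((n^2-1)(\omega+\omega^{-1})/24\big)\big| .
\]
Since $C\varepsilon^{-1/4}\le\varepsilon^{-1/2}$ for small $h$, the lemma follows.
\end{proof}

\subsection{Proof of Theorems \ref{t-mod} and \ref{t-large}}

\emph{Passage to arbitrary points.}
Let $P\in\PP(M,h)$. Let $P(\omega')$ be obtained from $P$ by replacing $\sigma$ with $\omega'\tau$ and $\Delta_3$ with $\Delta_3+\omega'\tau-\sigma$. Choose an integer $L=L(M)$ such that $P(\omega')\in\PP(2M,h)$ for $|\omega'-\omega|\le4/L$. Put $M'=\max(2M,4L^2)$.

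If $|\im\omega|\ge1/L$, then $P$ is a regular point of $\PP(M',h)$ with $y\ge1/L$. Otherwise choose $\xi_1<\re\omega<\xi_2$ in $\sqrt2+\frac1L\Z$, at distances between $1/L$ and $2/L$ from $\re\omega$. Consider the rectangle
\[
\xi_1\le\re\omega'\le\xi_2,\qquad|\im\omega'|\le1/L .
\]
For $m\neq0$ we have $|m\xi_j-l|\ge1/(4L^2|m|)$. So at every boundary point other than $\xi_1,\xi_2$, the point $P(\omega')$ is regular in $\PP(M',h)$. We take $\varepsilon$, $\delta$ and $\kappa$ suitable for $M'$.

\emph{The terms with $k\ge1$.}
Combine \eqref{e-c}, \eqref{e-Ik} and \eqref{e-K} with Lemma \ref{l-det}, and bound $\F_k$ by Lemma \ref{l-F}. The factors $\e(\pm n^2(\omega+\omega^{-1})/24)$ cancel. At regular points we get
\[
|e^{-N^2\Phi}I_{N,k}|\le y^{-C_1kN}e^{-ckN/h^2},
\]
with an integer $C_1=C_1(M)$. Apply the maximum principle in the rectangle to the holomorphic function
\[
\big((\omega'-\xi_1)(\omega'-\xi_2)\big)^{C_1kN}\,\big(e^{-N^2\Phi}I_{N,k}\big)(P(\omega')) .
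\]
On the boundary $|(\omega'-\xi_1)(\omega'-\xi_2)|\le C|\im\omega'|$, and at $\omega$ this product is at least $L^{-2}$ in modulus. Hence $|e^{-N^2\Phi}I_{N,k}|\le e^{-ckN/h^2}$ on all of $\PP(M,h)$. By Lemma \ref{l-cluster},
\begin{equation}\label{e-I0}
I_N=I_{N,0}+O\big(|e^{N^2\Phi}|\,e^{-cN/h^2}\big).
\end{equation}

\emph{The term with $k=0$.}
Let $P$ be regular; now $n=N$. Decrease $\kappa$ if necessary. By \eqref{e-ell},
\begin{equation}\label{e-weight}
|\e(\omega^{\pm1}\ell(A))|\le e^{C(1+\kappa/h)d}\le\varepsilon^{-d/2}\qquad\text{for }A\in\A_d,\ d\le\kappa N/h .
\end{equation}
If $d,d'\le\kappa N/h$, then \eqref{e-gauss} applies to every entry of the determinant in \eqref{e-K}. Put
\[
K_0=i^{N(N-1)/2}\,g^N\,\e\big((N^2-1)(\omega+\omega^{-1})/24\big).
\]
Lemma \ref{l-theta}(i), multilinearity and Hadamard's inequality give
\[
\det(m_{ab})=K_0\ \e\big(\omega\ell(A)+\omega^{-1}\ell(B)\big)\big(\sgn A\,\sgn B+O(e^{-cN/h^2})\big).
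\]
By \eqref{e-c} and \eqref{e-weight}, these terms sum to $K_0(B_N^\tau B_N^\sigma+O(e^{-cN/h^2}))$. By Lemma \ref{l-det}, the remaining terms of \eqref{e-K} contribute at most
\[
|K_0|\,(C/h)^N(8\varepsilon^{1/2})^{\kappa N/h}\le|K_0|\,e^{-cN/h^2}.
\]
Finally, the factor in front of $K$ in \eqref{e-Ik}, multiplied by $K_0$, is
\[
\frac{(-1)^{N(N-1)/2}\Lambda^{N^2}N}{g\,(\sqrt{\tau\sigma})^N}\,K_0
=\frac Ng\ \e\Big(-\frac{\omega+\omega^{-1}}{24}\Big)e^{N^2\Phi}.
\]
Together with \eqref{e-I0}, this proves Theorem \ref{t-mod}.

\emph{The limit of $B_N^\tau$.}
The $d$-th term of $B^\tau_N$ is at most $(8\varepsilon^{1/2})^d$ in modulus. For $d\le N/3$ it equals $\sum_{|\mu|=d}\prod_i(1-\e(\mu_i\omega))\varphi^\tau_{\mu_i}$, by Lemma \ref{l-theta}(iii). By \eqref{e-phi}, $B_N^\tau$ therefore differs by $O(e^{-cN/h})$ from
\[
B^\tau_\infty=\prod_{m\ge1}\frac1{1-(1-\e(m\omega))\varphi^\tau_m}
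=\e\Big(\frac{1+\omega}{24}\Big)\frac{\eta(-1/\tau)}{\prod_r\eta(\Delta_r/\tau)}=1+O(\varepsilon).
\]
The same holds for $\sigma$. Since $\eta(-1/\tau)=\e(-1/8)\sqrt\tau\,\eta(\tau)$, we have
\begin{equation}\label{e-H}
H=\frac1{\sqrt{\tau\sigma}}\ \e\Big(\frac18-\frac{\omega+\omega^{-1}}{24}\Big)B_\infty^\tau B_\infty^\sigma .
\end{equation}
This proves Theorem \ref{t-large} at regular points. The function $I_N/(NHe^{N^2\Phi})-1$ is holomorphic also for real $\omega$. The maximum principle in the rectangle extends the estimate to all points. \hfill$\square$

\section{Fourier coefficients}

\subsection{The Bekenstein--Hawking entropy}
Expand
\[
I_N=\sum d_N(Q,J)\,s_1^{Q_1}s_2^{Q_2}s_3^{Q_3}p^{J_1}q^{J_2}.
\]
Since $s_1s_2s_3=pq$, the sum is over $(Q,J)\in\Z^5$ modulo $(1,1,1,-1,-1)$. For $s_r=x^2$ and $p=q=x^3$ we write $I_N=\sum_jd_N(j)x^j$.

The supersymmetric black holes of \cite{GR,KLR} have electric charges $Q_r$ and angular momenta $J_1,J_2$. Their entropy is \cite{KL,CKKN}
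\begin{equation}\label{e-SBH}
S_{BH}(Q,J)=2\pi\sqrt{Q_1Q_2+Q_2Q_3+Q_3Q_1-\tfrac12N^2(J_1+J_2)},
\end{equation}
and their charges obey the relation
\begin{equation}\label{e-con}
Q_1Q_2Q_3+\tfrac12N^2J_1J_2=\big(Q_1+Q_2+Q_3+\tfrac12N^2\big)\,(S_{BH}/2\pi)^2 .
\end{equation}
Below, these two formulas serve only as definitions.

Let $\bar Q=(Q_1+Q_2+Q_3)/3$ and put
\[
j_i=\frac{J_i+\bar Q}{N^2},\qquad\gamma_r=\frac{Q_r-\bar Q}{N^2},\qquad h=(j_1+j_2)^{-1/3}.
\]
These numbers depend only on the class of $(Q,J)$. On the hyperplane \eqref{e-bal}, with coordinates $\Delta_1,\Delta_2,\tau,\sigma$, consider the function
\[
S(P)=N^2\Phi-2\pi i\Big(\sum_rQ_r\Delta_r+J_1\tau+J_2\sigma\Big).
\]

\begin{thm}\label{t-bh}
For every $M>1$ there is $j_0$ with the following property. Let $N\ge1$, and assume that
\begin{equation}\label{e-range}
j_1,j_2\ge j_0,\qquad\frac1M\le\frac{j_1}{j_2}\le M,\qquad
\gamma_r\le\Big(1-\frac1M\Big)\frac{j_1+j_2}{(108\,j_1j_2)^{1/3}}\quad(r=1,2,3).
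\end{equation}
\begin{enumerate}
\item[(i)] The function $S$ has a critical point $P_*$ in the domain of convergence of $I_N$. There is $t\in\R$ such that the charges $Q'_r=Q_r+t$, $J'_i=J_i-t$ satisfy \eqref{e-con} and $\re S(P_*)=S_{BH}(Q',J')$.
\item[(ii)] For $(Q,J)\in\Z^5$,
\[
d_N(Q,J)=2\re\big(\mathcal K\,e^{S(P_*)}\big)+O\Big(\frac{h^2}{N^2}\,\big|\mathcal K\,e^{S(P_*)}\big|\Big),
\qquad\mathcal K=\frac{4\pi^2N\,H(P_*)}{\sqrt{\det(-S''(P_*))}} .
\]
The square root is the one given by the Gaussian integral. Moreover,
\[
\max\big(|d_N(Q,J)|,\ |d_N(Q+(1,0,0),J)|\big)\ \asymp\ h^5N^{-3}\,e^{S_{BH}(Q',J')} .
\]
\item[(iii)] For $j\ge6j_0N^2$, let $(Q',J')$ be the charges given by \textup{(i)} for $Q=0$ and $J_1=J_2=j/6$. Then
\[
\max\big(|d_N(j)|,\ |d_N(j+1)|\big)\ \asymp\ (N^2/j)^{1/3}\,e^{S_{BH}(Q',J')} .
\]
\end{enumerate}
\end{thm}

Part (i) is the extremization principle of \cite{HHZ,CCMM,CKKN}. We include the computation because we need the position of $P_*$. Two neighbouring coefficients are taken in (ii) and (iii) because the main term oscillates.

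\begin{proof}
(i) We have $j_i\asymp h^{-3}$. Since $\sum\gamma_r=0$, we also have $\gamma_r=O(1/h)$. By Rouch\'e's theorem, the equation
\begin{equation}\label{e-cubic}
2\prod_r(\xi-\gamma_r)=(\xi+j_1)(\xi+j_2)
\end{equation}
has a root $\xi=\e(-1/3)\,(j_1j_2/2)^{1/3}(1+O(h))$. Define $P_*$ by
\[
\Delta_r=-\frac\beta{\xi-\gamma_r},\qquad\tau=-\frac\beta{\xi+j_1},\qquad\sigma=-\frac\beta{\xi+j_2},
\]
where $\beta=\frac13\xi(1+O(h))$ is determined by \eqref{e-bal}. Then $\Phi(P_*)=2\pi i\beta$.

On the hyperplane, $S=N^2S_0+2\pi i\bar Q$, where
\[
S_0=\Phi-2\pi i\Big(\sum_r\gamma_r\Delta_r+j_1\tau+j_2\sigma\Big).
\]
The gradient of $S_0$ in $\C^5$ at $P_*$ is $-2\pi i\xi\,(1,1,1,-1,-1)$. So $P_*$ is a critical point on the hyperplane. As $S_0$ is homogeneous of degree one, $S_0(P_*)=2\pi i\xi$.

Put $Q'_r=N^2(\gamma_r-\re\xi)$, $J'_i=N^2(j_i+\re\xi)$ and $\varsigma=-N^2\im\xi$. Then $\varsigma=\re S(P_*)/2\pi>0$, and \eqref{e-cubic} becomes
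\[
\prod_r(Q'_r+i\varsigma)+\tfrac12N^2(J'_1-i\varsigma)(J'_2-i\varsigma)=0 .
\]
Its imaginary part says that $2\pi\varsigma=S_{BH}(Q',J')$. Its real part is \eqref{e-con}.

At $P_*$ the periods have modulus $\asymp h$ and argument $\pi/3+O(h)$. Also
\[
3\Delta_r=-1+\tau+\sigma-\gamma_r/\xi+O(h^2),
\]
so that
\[
3\im\Delta_r=\frac{\sqrt3}{2|\xi|}\Big(\frac{j_1+j_2}{(108\,j_1j_2)^{1/3}}-\gamma_r\Big)+O(h^2)\ \ge\ ch .
\]

(ii) The coefficient $d_N(Q,J)$ is the integral of $I_N\,s^{-Q}p^{-J_1}q^{-J_2}$ over the real four-dimensional torus on which all imaginary parts are those of $P_*$. Let $\lambda=4\pi^2\im\tau\,\im\sigma$. We divide the torus according to whether $\lambda\re f_1\le1$.

\emph{The set where $\lambda\re f_1\le1$.}
By \eqref{e-I},
\begin{equation}\label{e-crude}
\log|I_N|\le N^2\sum_m\frac{\max(\re f_m,0)}m .
\end{equation}
We have $\lambda|f_m|\le C/m^2$ for all $m$. For fixed $m$ we have $\lambda|f_m|\le8/m^2+o(1)$ as $h\to0$, uniformly on the torus. So on this set
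\[
\lambda N^{-2}\log|I_N|\le1+8\sum_{m\ge2}m^{-3}+o(1)<2.7 .
\]
On the other hand $\lambda\re\Phi(P_*)=\pi^3\sqrt3/18+O(h)>2.9$. Hence this set contributes $O(|e^{S(P_*)}|e^{-cN^2/h^2})$.

\emph{The set where $\lambda\re f_1>1$.}
Since $|1-p|,|1-q|\ge ch$, here we must have $|1-p|,|1-q|\le Ch$ and $|1-s_r|\ge c$. Choose the logarithms so that $\tau,\sigma=O(h)$ and $\alpha_r=-\re\Delta_r\in[c,1-c]$. Then $\sum\Delta_r-\tau-\sigma$ is $-1$ or $-2$. Complex conjugation of $s_r,p,q$ exchanges the two cases. So their total contribution is twice the real part of the integral over the set $\mathcal M$ where \eqref{e-bal} holds.

On $\mathcal M$,
\[
\re f_1=\frac2{\pi^2}\,\frac{\im(\tau\sigma)}{|\tau\sigma|^2}\prod_r\sin\pi\alpha_r+O(1/h).
\]
Thus $\im(\tau\sigma)\ge ch^2$, and $\mathcal M\subset\PP(M_1,h)$ for some $M_1=M_1(M)$. By Theorem \ref{t-large}, the integrand on $\mathcal M$ is $NHe^{S}(1+O(e^{-cN/h}))$.

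Use the bounded real coordinates $z=(\alpha_1,\alpha_2,\re\tau/h,\re\sigma/h)$, and let $z_*$ correspond to $P_*$. Since $\lambda\re f_1(P_*)=27/8+O(h)$, the set $\mathcal M$ contains a ball of fixed radius about $z_*$. The functions $h^2S_0$ and $hH$ have bounded derivatives of each order in $z$, and $|hH|\asymp1$ by \eqref{e-H}. Up to an additive constant and an error $O(h)$ in the $C^3$ norm, $h^2\re S_0$ equals
\[
\frac{\pi h^2}{\im\tau\,\im\sigma}\ \alpha_1\alpha_2(1-\alpha_1-\alpha_2)\,\sin\vartheta_1\sin\vartheta_2\sin(\vartheta_1+\vartheta_2),
\]
where $\vartheta_1=\arg\tau$ and $\vartheta_2=\arg\sigma$. The logarithm of this function has negative definite Hessian in $(\alpha,\vartheta)$. Its unique maximum is at $\alpha_r=1/3$, $\vartheta_i=\pi/3$. The exact critical point $z_*$ is within $O(h)$ of it. Therefore
\[
\re S(z)\le\re S(z_*)-c\,N^2h^{-2}|z-z_*|^2\qquad\text{on }\mathcal M .
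\]
Laplace's method with the large parameter $N^2/h^2$ now applies uniformly. Since $e^{-cN/h}=O(h^2/N^2)$, it gives the formula for $d_N(Q,J)$. The Jacobian of the change of coordinates is $h^2$, so
\[
|\mathcal K|\asymp h^2\cdot Nh^{-1}\cdot(h^2/N^2)^2=h^5N^{-3}.
\]

The coefficient $d_N(Q+(1,0,0),J)$ is the same integral with the extra factor $s_1^{-1}$. At $P_*$ this factor is $\e(1/3)+O(h)$. For every complex $W$ we have $\max(|\re W|,|\re(\e(1/3)W)|)\ge|W|/2$. This proves (ii).

(iii) Put $x=\e((\tau+1)/3)$, so that $\sigma=\tau$ and $\Delta_r=(2\tau-1)/3$. This parametrizes a circle in the torus of (ii) for $\gamma_r=0$ and $j_1=j_2=j/6N^2$. By symmetry the circle passes through $P_*$. The pointwise estimates above did not use the integrality of the charges, so they hold on the circle. The one-dimensional Laplace method gives a prefactor of size $h\cdot Nh^{-1}\cdot h/N=h$. Passing from $j$ to $j+1$ inserts the factor $x^{-1}=\e(-1/3)+O(h)$, and we conclude as before.
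\end{proof}

\subsection{Remarks on the range of validity}
The proof of (i) shows that the last condition in \eqref{e-range} is, to leading order in $h$ and up to the margin $1/M$, the condition for $P_*$ to lie in the domain of convergence of $I_N$.

Some restriction on the parameters in Theorem \ref{t-large} is necessary. For small $s_r,p,q$ the integral $I_N$ tends to $\prod_m(1-f_m)^{-1}$ \cite{KMMR}, so $N^{-2}\log|I_N|\to0$. On $\PP(M,h)$ the limit is $\re\Phi>0$. Thus there is a phase transition between the two regions. More precisely, in any connected open set of parameters that meets both regions, $I_N$ has zeros for all large $N$. Otherwise \eqref{e-crude} and Harnack's theorem would give a harmonic limit of $N^{-2}\log|I_N|$ that vanishes on an open set without vanishing identically.

\begin{thebibliography}{ACKKN}

\bibitem[ABMM]{ABMM} O. Aharony, F. Benini, O. Mamroud, P. Milan, \emph{A gravity interpretation for the Bethe Ansatz expansion of the $\mathcal N=4$ SYM index}, arXiv:2104.13932.

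\bibitem[ACKKN]{ACKKN} P. Agarwal, S. Choi, J. Kim, S. Kim, J. Nahmgoong, \emph{AdS black holes and finite $N$ indices}, arXiv:2005.11240.

\bibitem[AM]{AM} A. Arabi Ardehali, S. Murthy, \emph{The 4d superconformal index near roots of unity and 3d Chern--Simons theory}, arXiv:2104.02051.

\bibitem[Ar]{Ar} A. Arabi Ardehali, \emph{Cardy-like asymptotics of the 4d $\mathcal N=4$ index and $AdS_5$ blackholes}, arXiv:1902.06619.

\bibitem[BM]{BM} F. Benini, P. Milan, \emph{Black holes in 4d $\mathcal N=4$ super-Yang--Mills}, arXiv:1812.09613.

\bibitem[CCMM]{CCMM} A. Cabo-Bizet, D. Cassani, D. Martelli, S. Murthy, \emph{Microscopic origin of the Bekenstein--Hawking entropy of supersymmetric $AdS_5$ black holes}, arXiv:1810.11442.

\bibitem[CJKN]{CJKN} S. Choi, S. Jeong, S. Kim, J. Nahmgoong, \emph{Exact QFT duals of AdS black holes}, arXiv:2111.10720.

\bibitem[CK]{CK} D. Cassani, Z. Komargodski, \emph{EFT and the SUSY index on the 2nd sheet}, arXiv:2104.01464.

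\bibitem[CKKN]{CKKN} S. Choi, J. Kim, S. Kim, J. Nahmgoong, \emph{Large AdS black holes from QFT}, arXiv:1810.12067.

\bibitem[DS]{DS} P. Diaconis, M. Shahshahani, \emph{On the eigenvalues of random matrices}, J. Appl. Probab. 31A (1994), 49--62.

\bibitem[FV1]{FV1} G. Felder, A. Varchenko, \emph{The elliptic gamma function and $\SL(3,\Z)\ltimes\Z^3$}, Adv. Math. 156 (2000), 44--76.

\bibitem[FV2]{FV2} G. Felder, A. Varchenko, \emph{$q$-deformed KZB heat equation: completeness, modular properties and $\SL(3,\Z)$}, Adv. Math. 171 (2002), 228--275.

\bibitem[FV3]{FV3} G. Felder, A. Varchenko, \emph{Hypergeometric theta functions and elliptic Macdonald polynomials}, Int. Math. Res. Not. 2004, no. 21, 1037--1055.

\bibitem[Ga]{Ga} A. Gadde, \emph{Modularity of supersymmetric partition functions}, arXiv:2004.13490.

\bibitem[GHLP]{GHLP} A. Gonz\'alez Lezcano, J. Hong, J. T. Liu, L. A. Pando Zayas, \emph{Sub-leading structures in superconformal indices: subdominant saddles and logarithmic contributions}, arXiv:2007.12604.

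\bibitem[GR]{GR} J. B. Gutowski, H. S. Reall, \emph{Supersymmetric $AdS_5$ black holes}, JHEP 02 (2004), 006.

\bibitem[HHZ]{HHZ} S. M. Hosseini, K. Hristov, A. Zaffaroni, \emph{An extremization principle for the entropy of rotating BPS black holes in $AdS_5$}, arXiv:1705.05383.

\bibitem[Ho]{Ho} M. Honda, \emph{Quantum black hole entropy from 4d supersymmetric Cardy formula}, arXiv:1901.08091.

\bibitem[KL]{KL} S. Kim, K. Lee, \emph{$1/16$-BPS black holes and giant gravitons in the $AdS_5\times S^5$ space}, JHEP 12 (2006), 077.

\bibitem[KLR]{KLR} H. K. Kunduri, J. Lucietti, H. S. Reall, \emph{Supersymmetric multi-charge $AdS_5$ black holes}, JHEP 04 (2006), 036.

\bibitem[KMMR]{KMMR} J. Kinney, J. Maldacena, S. Minwalla, S. Raju, \emph{An index for 4 dimensional super conformal theories}, Comm. Math. Phys. 275 (2007), 209--254.

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Affine root systems and Dedekind's $\eta$-function}, Invent. Math. 15 (1972), 91--143.

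\bibitem[Mu]{Mu} S. Murthy, \emph{The growth of the $\frac1{16}$-BPS index in 4d $\mathcal N=4$ SYM}, arXiv:2005.10843.

\bibitem[Ra]{Ra} E. M. Rains, \emph{Limits of elliptic hypergeometric integrals}, Ramanujan J. 18 (2009), 257--306.

\bibitem[Su]{Su} Y. Sun, \emph{Traces of intertwiners for quantum affine $sl_2$ and Felder--Varchenko functions}, Comm. Math. Phys. 347 (2016), 573--653.

\end{thebibliography}
\end{document}
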